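# The optimal constant for Latin transversals and rainbow Hamilton cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős and Spencer proved that an $n\times n$ array has a Latin transversal if no symbol occurs more than $(n-1)/16$ times. The best constant known has been $27/256$. We show that $n-n^{1-c}$ occurrences can be allowed, for an absolute constant $c>0$. This is asymptotically optimal and answers a question of Pokrovskiy and Sudakov. We also obtain the optimal constant $1/2$ for rainbow Hamilton cycles in complete graphs, and the optimal constant for every minimum degree ratio above $1/2$. No local condition is imposed on the colouring. All three results follow from one rounding theorem for doubly stochastic matrices.

## 1. Introduction

A colouring of the edges of a graph, or the cells of an array, is *$k$-bounded* if each colour is used at most $k$ times. A set of edges or cells is *rainbow* if its colours are distinct. A *Latin transversal* is a rainbow set of cells with one cell in each row and each column.

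### Previous results

**Arrays.** Erdős and Spencer [ES] introduced the lopsided local lemma to show that every $(n-1)/16$-bounded $n\times n$ array has a Latin transversal. Bissacot, Fernández, Procacci and Scoppola [BFPS] improved the constant to $27/256$. Pokrovskiy and Sudakov [PS] asked for the best constant and suggested that it is $1-o(1)$.

**Complete graphs.** Erdős and Stein asked for the largest $k$ such that every $k$-bounded colouring of $K_n$ has a rainbow Hamilton cycle. Albert, Frieze and Reed [AFR] showed that $k$ is linear, with constant $1/64$ (also quoted as $1/32$). Hahn and Thomassen [HT] conjectured that the bound $n/2-1$ forces a rainbow Hamilton path. This exact statement is false [PS].

**Minimum degree conditions.** Coulson, Keevash, Perarnau and Yepremyan [CKPY] proved a rainbow theorem for hypergraph factors and proposed that Dirac-type theorems generally have rainbow versions for bounded colourings. See [CP1, CP2, GJ, KMP, AHP] for other cases. These results require the colour classes to be a sufficiently small multiple of their natural size. Kathapurkar, Morris and Perarnau [KMP] raise the problem of finding the optimal bounds, noting that it is open even for $K_{n,n}$.

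**Optimal constants** were known in two restricted settings.

- With an additional bound on the number of edges of one colour at a vertex: for proper colourings [MPS], for a constant local bound [EGJ], and for a local bound $o(n/\log^4 n)$ [KKKO].
- For approximate conclusions. Chakraborti, Christoph, Hunter, Montgomery and Petrov [CCHMP] found partial transversals of size $n-n^{1-\Omega(1)}$ when every symbol occurs $n$ times, and proved an analogue for $K_n$. Peng and Yan [PY] found Hamilton cycles with $n-o(n)$ colours in proper $n/8$-bounded colourings of graphs of minimum degree $(1/2+\Omega(1))n$.

### New results

Throughout, $c=10^{-6}$ and $n$ is sufficiently large. We have not optimised $c$.

**Theorem 1.** *Every $(n-n^{1-c})$-bounded $n\times n$ array has a Latin transversal.*

A polynomial error term is necessary. The $n$-bounded arrays constructed in [CCHMP] have no partial transversal of size $n-\Omega(\sqrt n)$. Padding them with new rows and columns, as in [PS], shows that the bound in Theorem 1 cannot exceed $n-\Omega(\sqrt n)$.

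**Theorem 2.** *Every $(n/2-n^{1-c})$-bounded colouring of $K_n$ has a rainbow Hamilton cycle.*

The constant $1/2$ is optimal, since at least $n$ colours are needed.

**Theorem 3.** *Let $\eta=n^{-c/6}$, let $1/2+\eta\le d\le1$, and put $r(d)=(1+\sqrt{2d-1})^2/4$.*

1. *Every $(1-\eta)r(d)n/2$-bounded colouring of an $n$-vertex graph of minimum degree at least $dn$ has a rainbow Hamilton cycle.*
2. *Every $(1-\eta)r(d)n$-bounded colouring of a spanning subgraph of $K_{n,n}$ of minimum degree at least $dn$ has a rainbow perfect matching.*

*For each fixed $d\in(1/2,1)$, the constant $r(d)$ is best possible in both statements.*

In particular, minimum degree $(1/2+\eta)n$ forces a rainbow Hamilton cycle in every $n/8$-bounded colouring, proper or not.

These theorems follow from a weighted statement. A *line* is a row or a column. For a matrix $x$ with coloured cells, let $x(s)$ be the total weight of colour $s$, and let $x(v,s)$ be its weight in line $v$. Write $J$ for the all-ones matrix and $\|\cdot\|$ for the operator norm. We identify a permutation $\pi$ with the set of cells $(u,\pi(u))$. It is *cyclic* if it is a single $n$-cycle. Put
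$$K=n^c,\qquad \varepsilon=1/K.$$

**Theorem 4.** *Let $x$ be an $n\times n$ doubly stochastic matrix with a colouring $\chi$ of its cells. Suppose that*
$$x_{uv}\le K/n\ \text{ for all }u,v,\qquad \|x-J/n\|\le1-\varepsilon,\qquad x(s)\le1-\varepsilon\ \text{ for all }s.$$
*Then the support of $x$ contains a rainbow cyclic permutation.*

We do not determine the exact order of the error terms, and we do not treat hypergraphs.

### Outline

The main difficulty is that a line may contain very few colours. Following an idea of [CCHMP], we assign such colours to lines by a random matching. A colour confined to one line cannot be repeated in a permutation.

For a full transversal, this assignment must serve every line and have concentrated statistics. It must also leave enough flexibility to correct all imbalances. Concentrated rounding schemes for general matchings leave some vertices unmatched [CVZ, B]. In Section 2 we use the slack in the colour constraints to obtain all three properties from the stationary distribution of a Markov chain.

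Section 3 uses this assignment to reduce Theorem 4 to locally bounded colourings. Section 4 handles those colourings, and Section 5 deduces Theorems 1–3.

Implicit constants are absolute. *With overwhelming probability* means with probability $1-n^{-\omega(1)}$. We often use the Schur bound: if the absolute values of the entries of a matrix have line sums at most $b$, its norm is at most $b$. Auxiliary notation is local to each section.

## 2. Rounding a fractional assignment

We use Maurey's sampling argument in the following form.

**Fact 5.** *Let $\mathcal G$ be a finite set of $[-4,4]$-valued functions on a set of size $n^{O(1)}$. For $0<\delta<1$, the convex hull of $\mathcal G$ contains a $\delta$-net in the supremum norm of size $|\mathcal G|^{O(\delta^{-2}\log n)}$.*

Indeed, sample $O(\delta^{-2}\log n)$ functions from a given convex combination, average them, and apply Hoeffding's inequality at each point.

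Let $U$ be a set of *agents* and $S$ a set of *items*, with $n\le|U|\le7n$ and $|S|\le21n$. Put $\beta=\varepsilon/3$ and $\ell=K^2$. Each agent $a$ has a probability measure $p_a$ on $S$, and we assume
$$p(s):=\sum_a p_a(s)\le1-\beta\qquad(s\in S).$$
Let $\Omega=\{(a,s):p_a(s)>0\}$. For a function $f$ on $\Omega$, write $f_a=f(a,\cdot)$, and write $p_af_a$ for its mean under $p_a$.

**Lemma 6.** *There is a random injection $M:U\to S$, with $M(a)$ distributed as $p_a$ for each $a$, having the following properties.*

**(i)** *If $p_af_a=0$, $|f_a|\le\sigma_a$ and $\sum_a\sigma_a^2\le\sigma^2$, then*
$$\mathbb P\Big(\Big|\sum_af_a(M(a))\Big|\ge t\Big)\le6e^{-t/(2\ell\sigma)}.$$

**(ii)** *There are random numbers $\gamma_{ab}\in[0,1]$, indexed by unordered pairs of distinct agents and satisfying $\sum_b\gamma_{ab}\le3\ell$, such that the following holds. If $Z_a=f_a(M(a))$ has mean zero and $|Z_a|\le1$, and $q_{ab}\ge0$, then*
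$$\mathbb E\Big(\sum q_{ab}Z_aZ_b\Big)^2=O\Big(\ell^3\sum q_{ab}^2+\Big(\sum q_{ab}\Big)\,\mathbb E\sum\gamma_{ab}q_{ab}\Big).$$

**(iii)** *Let $0<\alpha\le1/2$, and let $\mathcal F$ be a family of at most $\exp(n^{0.1})$ functions $\Omega\to[-1,1]$. With overwhelming probability there are probability measures $\mu_a$ with pairwise disjoint supports, such that $\operatorname{supp}\mu_a\subseteq\operatorname{supp}p_a$, $\mu_a(M(a))\ge1-\alpha$, and for all $f\in\mathcal F$,*
$$\sum_a\mu_af_a=\sum_ap_af_a+O(n^{0.9}),$$
$$\sum_a\operatorname{Var}_{\mu_a}f_a\ge\frac{\alpha\beta^2}{12}\sum_a\operatorname{Var}_{p_a}f_a-O(n^{0.9}).$$

Part (iii) supplies the flexibility: some agents receive a second item, and a definite fraction of the variance survives.

**Proof.** A *state* is a pair $(M,B)$. Here $M:U\to S$ is injective, and items outside $M(U)$ are *free*. The map $B$ is an injection from a subset of $U$ to the free items, and $B(a)$ is the *spare* of $a$. We require all pairs $(a,M(a))$ and $(a,B(a))$ to lie in $\Omega$. States exist by Hall's theorem.

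*Walks.* Fix a state and put $z_a=1-p(M(a))\in[\beta,1]$. A *walk* is a sequence of *steps* $(a_1,s_1),\dots,(a_k,s_k)\in\Omega$ such that $s_i=M(a_{i+1})$ for $i<k$ and $s_k$ is free. Its weight is $z_{a_1}\prod_ip_{a_i}(s_i)$.

The matrix $T_{ab}=p_a(M(b))$ has column sums at most $1-\beta$. Thus the entries of $T^k$ sum to at most $|U|(1-\beta)^k$. In particular, if the current agent repeatedly samples an item and passes control to its holder under $M$, a free item is reached almost surely. Also $z^\top=\mathbf 1^\top(I-T)$, so $\sum_{i\ge0}z^\top T^i=\mathbf 1^\top$. These observations give:

- **(W1)** The walks with first step $(a,s)$ have total weight $z_ap_a(s)$.
- **(W2)** The total weight of all walks, each counted once for every occurrence of $(a,s)$, is $p_a(s)$.
- **(W3)** The walks of length $k$ have total weight at most $|U|(1-\beta)^{k-1}$.

*Moves.* By erasing loops, split the steps of each walk into some cycles and one path from $a_1$ to a free item. No agent is repeated within a piece. Each piece $P$ defines a *move*, which sets $M(a):=s$ for all its steps $(a,s)$.

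A cycle leaves $B$ unchanged. A path first removes its final item as a spare, if it was one. It then makes the old item $M(a_1)$ the spare of $a_1$, replacing any previous spare. In both cases the result is a state.

Let $r(P)$ be the total weight of the walks having $P$ as a piece, with multiplicity. Write $|P|$ for the number of steps, and $a\in P$ if agent $a$ occurs in $P$. Then
$$\sum_{P\ni(a,s)}r(P)=p_a(s),\qquad \sum_{P\ni a}r(P)|P|e^{|P|/\ell}\le3\ell.\tag{1}$$
The first identity is (W2). It shows that moves containing $a$ have total rate $1$, so those of length at most $\ell$ contribute at most $e\ell$ to the second sum. By (W3), the others contribute at most $\sum_{k>\ell}|U|(1-\beta)^{k-1}ke^{k/\ell}=o(1)$.

Consider the finite continuous-time Markov chain with these rates, and draw $(M,B)$ from a stationary distribution. For a function $F$ of the state, let $\Delta_PF$ be its change under $P$, and put $\mathcal LF=\sum_Pr(P)\Delta_PF$. Stationarity gives $\mathbb E\mathcal LF=0$. By (1),
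$$\mathcal L\,f_a(M(a))=p_af_a-f_a(M(a)).\tag{2}$$
In particular, $M(a)$ has law $p_a$.

*Concentration from drift.* The next argument is in the spirit of Chatterjee [C]. Suppose that $|\Delta_PF|\le\sum_{a\in P}\sigma_a$ for every move, where $\sum\sigma_a^2\le\sigma^2$. Put $\lambda=1/(\ell\sigma)$. For $\kappa\in[1,3]$, $\vartheta\ge0$ and any function $G$, we claim that
$$\mathcal LF\le-\kappa F+\vartheta(G-F)\quad\Longrightarrow\quad\mathbb Ee^{\lambda F}\le3+\vartheta\,\mathbb Ee^{\lambda G}.\tag{3}$$
We have $\lambda|\Delta_PF|\le|P|/\ell$ and $(\Delta_PF)^2\le|P|\sum_{a\in P}\sigma_a^2$. Using $e^t\le1+t+t^2e^{|t|}/2$ and (1), we obtain
$$\mathcal Le^{\lambda F}\le e^{\lambda F}(\lambda\mathcal LF+1).$$
Convexity gives $\lambda(G-F)e^{\lambda F}\le e^{\lambda G}$. Also $e^t(2-\kappa t)\le\kappa e^{2/\kappa-1}\le3$ for all $t$. Hence $\mathcal Le^{\lambda F}\le3-e^{\lambda F}+\vartheta e^{\lambda G}$. Taking expectations proves (3).

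*Proof of (i).* By (2), $F=\pm\sum_af_a(M(a))$ satisfies $\mathcal LF=-F$. Apply (3) with $2\sigma_a$ in place of $\sigma_a$, and then Markov's inequality.

*Proof of (ii).* Let $\gamma_{ab}$ be the total rate of moves containing both $a$ and $b$. The required bounds on $\gamma$ follow from (1). Put $Q=\sum q_{ab}Z_aZ_b$ and $Y_a=\sum_bq_{ab}Z_b$. Then
$$\Delta_PQ=\sum_{a\in P}Y_a\Delta_PZ_a+\sum_{\{a,b\}\subseteq P}q_{ab}\,\Delta_PZ_a\,\Delta_PZ_b.$$
Thus $\mathcal LQ=-2Q+R$ with $|R|\le4\sum\gamma_{ab}q_{ab}$. By Cauchy–Schwarz and (1),
$$\Gamma:=\sum_Pr(P)(\Delta_PQ)^2=O\Big(\ell\sum_aY_a^2+\ell^2\sum q_{ab}^2\Big).$$
Part (i) gives $\mathbb EY_a^2=O(\ell^2\sum_bq_{ab}^2)$. Finally,
$$0=\mathbb E\mathcal L(Q^2)=\mathbb E(-4Q^2+2QR+\Gamma),$$
so $3\mathbb EQ^2\le\mathbb ER^2+\mathbb E\Gamma$. Since $\gamma_{ab}\le1$, this proves (ii).

*Proof of (iii).* Let $\mathcal K$ be the convex hull of the following functions of $(a,s,t)$, as $f$ ranges over $\mathcal F$:
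$$f_a(t)-f_a(s),\qquad f_a(s)-f_a(t),\qquad (f_a(t)-f_a(s))^2.$$
For $k\in\mathcal K$, put $\bar k=\sum_{a,s,t}p_a(s)p_a(t)k_a(s,t)$. We first show that for each fixed $k$, with probability at least $1-\exp(-n^{0.39})$,
$$\sum_{a\in\operatorname{dom}B}k_a(M(a),B(a))^+\ge\frac{\beta^2}{12}\bar k-n^{0.9}.\tag{4}$$

Write $k_a(s,t)=g_a(t)-g_a(s)+D_a(s,t)$, where $D_a$ is a nonnegative combination of squared differences. Define
$$w_a=k_a^+,\qquad w_a^\circ(s,t)=\big(g_a(t)-g_a(s)+D_a(s,t)/2\big)^+.$$
Both take values in $[0,4]$. Since $D_a(s,s')+D_a(s',t)\ge D_a(s,t)/2$,
$$w_a^\circ(s,t)\le w_a(s,t),\qquad w_a^\circ(s,t)\le w_a(s,s')+w_a(s',t).\tag{5}$$
Let $u_a(t)=\sum_sp_a(s)w_a^\circ(s,t)$ and $V=\sum_ap_au_a$. Then $V\ge\bar k/2$. Consider
$$G_0=\sum_au_a(M(a)),\quad G_1=\sum_{a\in\operatorname{dom}B}u_a(B(a)),\quad G_2=\sum_{a\in\operatorname{dom}B}w_a(M(a),B(a)).$$

By (2), $\mathcal LG_0=V-G_0$.

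Paths starting at $a$ make $M(a)$ its spare, and have total rate $z_a\in[\beta,1]$. An existing spare is otherwise lost only to a path ending at it, which happens at rate at most $1$. Therefore $\mathcal LG_1\ge\beta G_0-2G_1$.

Now let $a\in\operatorname{dom}B$. Its term in $G_2$ is affected only by moves containing $a$ or taking $B(a)$, and these have total rate at most $2$. Consider a walk with first step $(a,s)$, and the piece containing that step. If this piece is a cycle, it changes the pair $(M(a),B(a))$ to $(s,B(a))$. If it is the path, it changes the pair to $(s,M(a))$. By (5), in either case the new term is at least
$$w_a^\circ(s,B(a))-w_a(M(a),B(a)).$$
By (W1), these pieces have total rate at least $\beta p_a(s)$. All new terms are nonnegative, so summing over $s$ and $a$ gives $\mathcal LG_2\ge\beta G_1-3G_2$.

Put $F_0=V-G_0$, $F_1=\beta V/2-G_1$ and $F_2=\beta^2V/6-G_2$. We have shown
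$$\mathcal LF_0=-F_0,\qquad\mathcal LF_1\le\beta F_0-2F_1,\qquad\mathcal LF_2\le\beta F_1-3F_2.$$
A move $P$ affects at most $|P|+1$ agents, so we may use $\sigma_a=8$ in (3). Three applications give $\mathbb Ee^{\lambda F_2}\le6$ for $\lambda=1/(8\ell\sqrt{|U|})$. Markov's inequality proves (4).

By Fact 5, $\mathcal K$ has an $n^{-0.1}$-net of size $\exp(O(n^{0.3}\log n))$. Hence, with overwhelming probability, (4) holds for all $k\in\mathcal K$ with error $O(n^{0.9})$.

The left side of (4) is the maximum of $\sum_at_ak_a(M(a),B(a))$ over $t\in[0,1]^{\operatorname{dom}B}$. By the minimax theorem, there is a single $t$ such that
$$\sum_at_ak_a(M(a),B(a))\ge\frac{\beta^2}{12}\bar k-O(n^{0.9})\qquad\text{for all }k\in\mathcal K.\tag{6}$$
Let $\mu_a$ put mass $\alpha t_a$ on $B(a)$, if it exists, and the remaining mass on $M(a)$.

For the signed differences, $\bar k=0$. Thus (6) gives $\sum\mu_af_a=\sum f_a(M(a))+O(n^{0.9})$. Part (i) and a union bound over $\mathcal F$ now give the first conclusion. For the squared differences, $\bar k=2\sum\operatorname{Var}_{p_a}f_a$. The second conclusion follows from (6) and
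$$\operatorname{Var}_{\mu_a}f_a\ge\tfrac12\alpha t_a\big(f_a(B(a))-f_a(M(a))\big)^2.\qquad\square$$

## 3. Reduction to locally bounded colourings

Put $\rho=K^{-14}$. Call a nonnegative $n\times n$ matrix $y$ with coloured cells *tame* if:

- **(Y1)** all line sums are $1\pm\rho^3$;
- **(Y2)** $\|y-J/n\|\le1-\rho$;
- **(Y3)** all entries are at most $\rho^{-60}/n$;
- **(Y4)** $y(s)\le1-\rho$ and $y(v,s)\le\rho^{20}$ for all colours $s$ and lines $v$.

Theorem 4 follows from the next two propositions.

**Proposition 7.** *Under the hypotheses of Theorem 4, there are a matrix $y$ with $\operatorname{supp}y\subseteq\operatorname{supp}x$ and a colouring $\chi'$ for which $y$ is tame, such that every $\chi'$-rainbow permutation in $\operatorname{supp}y$ is $\chi$-rainbow.*

**Proposition 8.** *The support of a tame matrix contains a rainbow cyclic permutation.*

This section proves Proposition 7. Here $uv$ denotes the cell where the lines $u$ and $v$ cross, whichever of them is the row.

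### 3.1. Agents and items

Repeatedly merge two colours of weight at most $1/4$. This preserves the hypotheses, and rainbow sets for the merged colouring are rainbow for the original one. So we may assume there are at most $4n+1$ colours.

Put $\theta=K^{-400}$. A colour $s$ is *heavy at* a line $v$ if $x(v,s)\ge\theta$. A cell is *light* if its colour is heavy at neither of its lines. Let $\tilde x$ be the restriction of $x$ to light cells, and let $\lambda_s=\tilde x(s)$. Note that $\tilde x(v,s)\le\theta$ always.

The agents are the lines and one agent $\hat s$ for each colour $s$. The items are the colours and two private *blanks* for each agent. Any probability not assigned to colours below is split equally between the agent's blanks.

Set $p_{\hat s}(s)=\lambda_s+\varepsilon/4$. For a line $v$, let $b_v$ be the total weight in $v$ of colours not heavy at $v$. Define $p_v$ and a function $k_v$ on its support as follows.

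- If $b_v\ge\varepsilon/4$, set $p_v(s)=x(v,s)$ for $s$ heavy at $v$, and $k_v(\tau)=\mathbf 1[\tau\text{ is blank}]/b_v$.
- If $b_v<\varepsilon/4$, set $p_v(s)=x(v,s)/(1-b_v)$ for $s$ heavy at $v$, and $k_v\equiv1$.

In both cases $0\le k_v\le4K$ and $p_vk_v=1$.

A colour $s$ is heavy at no more than $1/\theta$ rows and $1/\theta$ columns. Its cells that are heavy at both lines therefore have weight at most $\theta^{-2}K/n=o(\varepsilon)$. Consequently
$$p(s)\le\frac{x(s)-\lambda_s+o(\varepsilon)}{1-\varepsilon/4}+\lambda_s+\frac\varepsilon4\le1-\frac\varepsilon3.$$
Blanks have load at most $1/2$. Thus Lemma 6 applies, and we use it with $\alpha=K^{-4}$.

For a cell $e$ in line $v$ and $\tau\in\operatorname{supp}p_v$, define
$$h_v(\tau,e)=\begin{cases}\mathbf 1[\tau=\chi(e)]/p_v(\chi(e))&\text{if $\chi(e)$ is heavy at }v,\\ k_v(\tau)&\text{otherwise.}\end{cases}$$
Then $0\le h_v\le1/\theta$, and the definitions give
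$$\sum_\tau p_v(\tau)h_v(\tau,e)=1,\qquad\sum_{e\in v}x_eh_v(\tau,e)=1.\tag{7}$$

### 3.2. Preserving the spectral gap

Let $\Omega_1$ and $\Omega_2$ consist of the pairs $(v,\tau)\in\Omega$ with $v$ a row or a column, respectively. Give $(v,\tau)$ probability $p_v(\tau)/n$. Define a kernel on $\Omega_1\times\Omega_2$ by
$$W\big((u,\tau),(v,\tau')\big)=nx_{uv}\,h_u(\tau,uv)\,h_v(\tau',uv)-1.$$
Then $|W|\le L:=K^{801}$. By (7), the nonnegative kernel $W+1$ has mean $1$ in each variable. Hence $W$, as an operator $L^2(\Omega_2)\to L^2(\Omega_1)$, has norm at most $1$.

Let $\Pi_i$ be conditional expectation on $\Omega_i$ given the line. By (7), $\Pi_1W\Pi_2$ has kernel $nx_{uv}-1$, and so has norm at most $1-\varepsilon$. Put
$$\zeta=\alpha\beta^2/24=K^{-6}/216,\qquad\Lambda_i=(1-\zeta)I+\zeta\Pi_i.$$
Expanding the product gives
$$\|\Lambda_1W\Lambda_2\|\le1-\zeta^2\varepsilon.\tag{8}$$

Let $\mathcal H_1$ be the convex hull of the functions $\pm W(\cdot,\omega)$, and let $\mathcal H_2$ be that of the functions $\pm W(\omega,\cdot)$. All these functions have mean zero. In Lemma 6(iii), let $\mathcal F$ consist of the following functions, extended by zero to $\Omega$:

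- the members of $n^{-1/30}$-nets of $\mathcal H_1/L$ and $\mathcal H_2/L$, and their squares;
- for each line $u$, the function $(v,\tau)\mapsto n\tilde x_{uv}k_v(\tau)/(4K^2)$ on the lines $v$ crossing $u$.

By Fact 5 we can take $|\mathcal F|\le\exp(O(n^{1/15}\log^2n))$. Suppose the conclusion of Lemma 6(iii) holds, and put $\bar k_v=\mu_vk_v$. The second group of functions gives, for every line $u$,
$$\sum_v\tilde x_{uv}\bar k_v=\sum_v\tilde x_{uv}\pm K^{-100}.\tag{9}$$

For a function $f$ on $\Omega_i$, define $(P_if)(v)=\mu_vf_v$. Norms of functions on rows or columns are taken with respect to the uniform probability measure. We have
$$(\mu_vf_v)^2=\mu_v(f_v^2)-\operatorname{Var}_{\mu_v}f_v,\qquad \|f\|^2-2\zeta\|f-\Pi_if\|^2\le\|\Lambda_if\|^2.$$
Since $L^2n^{-1/30}=o(K^{-100})$, the first group of functions therefore gives, for every $f\in\mathcal H_i$,
$$\Big|\frac1n\sum_v(P_if)(v)\Big|\le K^{-100},\qquad\|P_if\|^2\le\|\Lambda_if\|^2+K^{-100}.\tag{10}$$

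Define
$$y^0_{uv}=x_{uv}\Big(\sum_\tau\mu_u(\tau)h_u(\tau,uv)\Big)\Big(\sum_\tau\mu_v(\tau)h_v(\tau,uv)\Big).$$
Its entries are at most $L/n$, and on light cells $y^0_{uv}=x_{uv}\bar k_u\bar k_v$.

**Claim.** *The line sums of $y^0$ are $1\pm K^{-100}$, and $\|y^0-J/n\|\le1-2\rho$.*

*Proof.* For a function $g$ on columns, put
$$Vg=\frac1n\sum_{v,\tau}g(v)\mu_v(\tau)W(\cdot,(v,\tau)).$$
Then $y^0-J/n=P_1V$ and $V^*=P_2W^*$. Moreover, $Vg\in\mathcal H_1$ whenever $\|g\|_{L^1}\le1$. Taking $g=n\mathbf 1_{\{v\}}$ in the first part of (10) gives the column sums. The row sums are symmetric.

Apply the second part of (10) to $Vg$ for unit vectors $g$. Then apply it to $W^*\Lambda_1\phi\in\mathcal H_2$ for unit vectors $\phi$. This gives
$$\|P_1V\|^2\le\|\Lambda_1V\|^2+K^{-100}=\|P_2W^*\Lambda_1\|^2+K^{-100}\le\|\Lambda_2W^*\Lambda_1\|^2+2K^{-100}.$$
Now use (8) and $\zeta^2\varepsilon=\Omega(K^{-13})$. $\square$

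### 3.3. Estimates for light cells

Light cells of colour $s$ will be used only if $M(\hat s)=s$. Put
$$\xi_s=\frac{\mathbf 1[M(\hat s)=s]}{\lambda_s+\varepsilon/4},\qquad k_v^*=k_v(M(v)),\qquad F_{uv}=\tilde x_{uv}(\xi_{\chi(uv)}-1).$$
The variables $Z_s=(\xi_s-1)/(4K)$ and $Z_v=(k_v^*-1)/(4K)$ have mean zero and absolute value at most $1$. We claim that the following hold simultaneously with probability $1-o(1)$.

- **(E1)** Every line sum of $F$ has absolute value at most $K^{-50}$.
- **(E2)** If $\tilde x(u,s)\ge K^{20}/n$, then $\sum_{v:\chi(uv)=s}\tilde x_{uv}k_v^*=(1\pm K^{-3})\tilde x(u,s)$.
- **(E3)** $\|F\|\le K^{-97}$.
- **(E4)** All but at most $K^{14}$ colours $s$ satisfy $\sum_{uv:\chi(uv)=s}\tilde x_{uv}k_u^*k_v^*\le\lambda_s+\varepsilon/20$.

Properties (E1) and (E2) hold with overwhelming probability by Lemma 6(i). For (E1) take $\sigma=4K\sqrt\theta$, and for (E2) take $\sigma=4K\sqrt{K\tilde x(u,s)/n}$.

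For (E3), let $u,u'$ be rows and write
$$\frac{(FF^\top)_{uu'}}{16K^2}=\sum_v\tilde x_{uv}\tilde x_{u'v}Z_{\chi(uv)}Z_{\chi(u'v)}=D_{uu'}+Q_{uu'},$$
where $D_{uu'}$ contains the terms with $\chi(uv)=\chi(u'v)$. The coefficients total at most $K/n$ for each pair $(u,u')$, and at most $n$ over all pairs. Also
$$\sum_{u,u'}|D_{uu'}|\le\sum_{v,s}\tilde x(v,s)^2\le n\theta,$$
where $v$ runs over columns. Hence $\sum D_{uu'}^2\le K\theta$.

The coefficient of any $Z_sZ_t$ in $Q_{uu'}$ is at most $2K\theta/n$. So the squares of the coefficients of all the $Q_{uu'}$ sum to at most $2K\theta$. The sum of all these coefficients weighted by $\gamma$ is
$$\sum_{v,s}\tilde x(v,s)\sum_{t\ne s}\gamma_{\hat s\hat t}\,\tilde x(v,t)\le3\ell\theta n.$$
Lemma 6(ii) gives $\sum\mathbb EQ_{uu'}^2=O(\ell^3K\theta)$. Thus
$$\mathbb E\|F\|^4\le\mathbb E\sum_{u,u'}(FF^\top)_{uu'}^2=O(K^{11}\theta)=O(K^{-389}),$$
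and (E3) follows by Markov's inequality.

The sum in (E4) equals
$$\lambda_s+4K\sum_{\text{lines }v}\tilde x(v,s)Z_v+16K^2Q_s,\qquad Q_s=\sum_{uv:\chi(uv)=s}\tilde x_{uv}Z_uZ_v.$$
By Lemma 6(i) with $\sigma=4K\sqrt{2\theta}$, the linear term is at most $\varepsilon/40$ for every $s$ with overwhelming probability. By Lemma 6(ii),
$$\sum_s\mathbb EQ_s^2=O\Big(\ell^3\sum_ex_e^2+\frac Kn\cdot n\ell\Big)=O(K^7).$$
The expected number of colours with $16K^2|Q_s|>\varepsilon/40$ is therefore $O(K^{13})$. Markov's inequality gives (E4).

### 3.4. The tame matrix

Fix an outcome satisfying (E1)–(E4) and the conclusion of Lemma 6(iii). Note that $|\bar k_v-k_v^*|\le4K\alpha=4K^{-3}$.

Multiplying each light entry of $y^0$ of colour $s$ by $\xi_s$ gives the matrix
$$y^1_{uv}=y^0_{uv}+\bar k_uF_{uv}\bar k_v.$$
A few of its line sums need repair. Let $X$ be the set of lines $u$ with $|\sum_vF_{uv}\bar k_v|>K^{-50}$. By (E3) and $\bar k_v\le4K$, we have $|X|\le K^{-90}n$.

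For a light cell $uv$ of colour $s$, define a replacement $k_v^u$ for the factor $\bar k_v$.

1. If $u\notin X$, put $k_v^u=\bar k_v$.
2. If $u\in X$ and $\tilde x(u,s)<K^{20}/n$, put $k_v^u=1$.
3. Otherwise put $k_v^u=\bar k_v\,\tilde x(u,s)\big/\sum_{w:\chi(uw)=s}\tilde x_{uw}\bar k_w$.

In case 3, (E2) gives $k_v^u=(1+O(K^{-3}))\bar k_v$. For $u\in X$ and every colour $s$, we have
$$\sum_{v:\chi(uv)=s}\tilde x_{uv}k_v^u=\tilde x(u,s).\tag{11}$$
Let $y^2_{uv}=x_{uv}\xi_{\chi(uv)}k_u^vk_v^u$ on light cells, and let $y^2=y^0$ elsewhere. Obtain $y$ from $y^2$ by zeroing the light cells of the exceptional colours in (E4). Let $\chi'$ agree with $\chi$ on light cells and give every other cell its own new colour.

*Rainbow permutations.* If a non-light cell of colour $s$ has positive weight in $y$, then $\mu_v(s)>0$ for one of its lines $v$. If a light cell of colour $s$ has positive weight, then $\mu_{\hat s}(s)>0$. The supports of the $\mu_a$ are disjoint. So two positive cells with the same $\chi$-colour are either both light or in a common line. Hence a $\chi'$-rainbow permutation in $\operatorname{supp}y$ is $\chi$-rainbow.

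*Entries and local weights.* All light entries of $y^0,y^1,y^2$ are $O(K^4/n)$, and all others are at most $L/n$. The light cells of one colour in one line have $y^2$-weight $O(K^3\theta)$. This proves (Y3) and the second part of (Y4). It also shows that passing from $y^2$ to $y$ changes line sums and norm by $O(K^{17}\theta)$.

*Line sums.* In any line, the light cells whose other line lies in $X$ contribute $O(K^{-86})$. If $u\notin X$, its $y^2$-sum is therefore its $y^1$-sum plus $O(K^{-86})$. By the definition of $X$ and the Claim, this is $1+O(K^{-49})$.

If $u\in X$, then by (11) and (E1) its light cells have $y^2$-weight
$$\bar k_u\sum_s\xi_s\tilde x(u,s)+O(K^{-86})=\bar k_u\sum_v\tilde x_{uv}+O(K^{-49}).$$
By (9), this is their $y^0$-weight plus $O(K^{-49})$. This proves (Y1).

*Spectral gap.* By (E3), $\|y^1-y^0\|=O(K^{-95})$. The matrix $y^2-y^1$ has at most $|X|n$ nonzero entries, each $O(K^4/n)$, so its Frobenius norm is $O(K^{-41})$. Together with the Claim, this proves (Y2).

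*Colour weights.* The new singleton colours have weight at most $L/n$. Let $s$ be an old colour that is not exceptional. Its light cells to which case 2 was applied have $x$-weight at most $|X|K^{20}/n\le K^{-70}$. On its other light cells,
$$k_u^vk_v^u=(1+O(K^{-3}))\big(k_u^*k_v^*+O(K^{-2})\big).$$
Thus
$$y(s)\le\frac{\lambda_s+\varepsilon/20+O(K^{-2})}{\lambda_s+\varepsilon/4}\le1-\frac\varepsilon8\le1-\rho.$$
This proves (Y4) and completes the proof of Proposition 7. $\square$

## 4. Tame matrices

We split the indices into small random layers and match consecutive layers perfectly. Random layers are also used to build rainbow paths in [MPS]. Our layers are so small that each matching problem is almost uncoloured.

### 4.1. Tools

**Lemma 9.** *Let $A$ be a nonnegative $d\times d$ matrix with line sums $1\pm\delta$ and $\|A-J/d\|\le1-g$, where $g>0$ and $\delta\le g/100$.*

**(a)** *For every set $R$ of rows and set $C$ of columns,*
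$$A(R,C^c)+A(R^c,C)\ge\frac g4\min\{|R|+|C|,\ 2d-|R|-|C|\}.$$

**(b)** *There is a doubly stochastic matrix $D$ with $|D_e-A_e|\le(4\delta/g)A_e$ for all cells $e$.*

Here $A(R,C)$ is the total weight of $R\times C$.

**Proof.** Put $r=|R|$ and $r'=|C|$. By complementing both sets, assume $r+r'\le d$. Subtract their means from the two indicator vectors. The squared Euclidean norms of the resulting vectors sum to at most $r+r'-2rr'/d$. Hence
$$A(R,C)\le\frac{rr'}d+\frac{1-g}2\Big(r+r'-\frac{2rr'}d\Big)+\delta(r+r').$$
The left side of (a) is at least $(1-\delta)(r+r')-2A(R,C)$. This is at least $(g/2-3\delta)(r+r')$, which proves (a).

For (b), regard $D-A$ as a flow between rows and columns, with capacity $(4\delta/g)A_e$ in either direction on $e$. The prescribed net outflows sum to zero and have absolute value at most $\delta$. By (a), every cut has sufficient capacity, so the flow exists by max-flow min-cut. $\square$

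The matrix Freedman inequality [T] says the following. Suppose $X_i$ are $d\times d$ martingale differences of norm at most $R$. Suppose the sums of the conditional expectations of $X_iX_i^\top$ and of $X_i^\top X_i$ always have norm at most $\sigma^2$. Then
$$\mathbb P\Big(\Big\|\sum X_i\Big\|\ge t\Big)\le2d\exp\Big(-\frac{t^2}{2\sigma^2+2Rt/3}\Big).$$

**Lemma 10.** *Let $Y_1,Y_2,\dots$ be a finite adapted sequence of nonnegative $d\times d$ matrices with line sums at most $b$. Let $\bar Y_i$ be the conditional expectation of $Y_i$ given the past. Suppose $\sum\bar Y_i$ always has line sums at most $h$, and let $0<t\le1\le h$. Then, with probability at least $1-6d\exp(-t^2/(4bh))$, the norm and the absolute values of all line sums of $\sum(Y_i-\bar Y_i)$ are at most $t$.*

**Proof.** The conditional expectation of $(Y_i-\bar Y_i)(Y_i-\bar Y_i)^\top$ is at most that of $Y_iY_i^\top$ in the semidefinite order. The sum of the latter expectations is symmetric and entrywise nonnegative, with line sums at most $bh$. The same holds for the transposes. Apply Freedman's inequality with $R=2b$ and $\sigma^2=bh$, both to the matrices and to each line sum. $\square$

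A digraph on $d$ vertices is a *robust $(\nu,\tau)$-outexpander* if, whenever $\tau d\le|S|\le(1-\tau)d$, at least $|S|+\nu d$ vertices have at least $\nu d$ inneighbours in $S$.

**Theorem 11 (Lo and Patel [LP, Theorem 1.3]).** *Suppose $4(\log^2d/d)^{1/13}<\nu\le\tau\le\gamma/16<1/16$. Every robust $(\nu,\tau)$-outexpander on $d$ vertices with all indegrees and outdegrees at least $\gamma d$ has a directed Hamilton cycle.*

### 4.2. Proof of Proposition 8

Each *index* $v\in[n]$ labels one row and one column. A *conflict* is a pair of positive cells of the same colour that do not lie in a common line.

**Step 1: preparation.** Zero the diagonal of $y$ and all entries below $\rho^4/n$. This changes line sums and norm by $O(\rho^4)$. Each colour now has at most $\rho^{-4}n$ positive cells.

For each index $v$ and colour $s$, toss an independent fair coin to allow $s$ either in row $v$ or in column $v$. Multiply an entry by $4$ if its colour is allowed in both of its lines, and by $0$ otherwise. This preserves expectations.

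Expose the coins one colour at a time and apply Lemma 10 with $b=4\rho^{20}$ and $h=2$. With overwhelming probability, line sums and norm change by at most $\rho^3$. The same holds for every $y(s)$ by the bounded differences inequality, since the squared effects of the coins on $y(s)$ sum to $O(\rho^{20})$.

Fix such an outcome and keep the name $y$. Its line sums are $1+O(\rho^3)$, its entries are $O(\rho^{-60}/n)$, and $y(v,s)=O(\rho^{20})$. Both $\|y-J/n\|$ and all $y(s)$ are at most $1-\rho+O(\rho^3)$. Moreover, *every conflict now involves four distinct indices*.

**Step 2: random blocks.** Let $m=\lceil\rho^{-2000}\rceil=\lceil n^{0.028}\rceil$ and $T=\lfloor n/m\rfloor$. Partition $[n]$ uniformly at random into sets $V_1,\dots,V_T$ of size $m$ and a remainder $V_0$. *Block $j$* has rows $R_j$ and columns $C_j$, where
$$(R_j,C_j)=(V_j,V_{j+1})\quad(j<T),\qquad(R_T,C_T)=(V_T\cup V_0,\ V_1\cup V_0).$$
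Every line belongs to exactly one block. Put $m_j=|R_j|$ and $A_j=(n/m_j)\,y[R_j,C_j]$. With probability $1-o(1)$, the following hold.

- **(P1)** Each $A_j$ has line sums $1+O(\rho^3)$, and satisfies $A_j(v,s)=O(\rho^{20})$ and $\|A_j-J/m_j\|\le1-\rho/2$.
- **(P2)** $\sum_jA_j(s)\le1-\rho/2$ for every colour $s$.
- **(P3)** Block $T$ has no conflict. In every other block, all conflicts can be destroyed by deleting at most four lines.
- **(P4)** Let $i\ne j$ and let $v$ be a line of block $j$. Any rainbow permutation in $\operatorname{supp}A_i$ uses at most $21$ colours $s$ with $A_j(v,s)>0$.

*Proof of (P1).* Each $R_j$ and each $C_j$ is a uniformly random set of its size. By Hoeffding's inequality for sampling without replacement, the average over such a set of a fixed function bounded by $O(\rho^{-120})$ is within $\rho^{20}$ of its mean, with overwhelming probability. This gives the first two assertions.

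Put $F=y-J/n$. Apply the same estimate to all the functions $u\mapsto n^2F_{uv}F_{uv'}$ and $v\mapsto n^2F_{uv}F_{u'v}$. Let
$$F'=\sqrt{n/m_j}\,F[R_j,[n]],\qquad F''=A_j-J/m_j.$$
The entries of $F'^\top F'-F^\top F$ are at most $\rho^{20}/n$ in absolute value. Those of $F''F''^\top-F'F'^\top$ are at most $\rho^{20}/m_j$. Hence $\|F''\|^2\le\|F\|^2+2\rho^{20}$.

*Proof of (P2).* Write $X=\sum_jA_j(s)=\sum_ey_eI_e$, summing over cells of colour $s$. Here $I_e=n/m_j$ if $e$ lies in block $j$, and $I_e=0$ if it lies in no block. Put $k=\lceil\rho^{-2}\rceil$. Condition on the parts containing each index of a set $D$ of at most $2k$ indices.

If $e$ has at most one index in $D$, the conditional mean of $I_e$ is at most $1+O(k/n)$. This follows from $\sum_jm_j=n$ when it has none, and from the fact that each line lies in one block when it has one. Cells with both indices in $D$ contribute $O(k^2\rho^{-60}/m)$ to $X$. So the conditional mean of $X$ is at most $1-0.9\rho$.

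Expanding $X^k$ one factor at a time gives $\mathbb EX^k\le(1-0.9\rho)^k$. By Markov's inequality, $\mathbb P(X>1-\rho/2)\le e^{-0.4\rho k}$. Take a union bound over colours.

*Proof of (P3).* Two blocks together involve at most $5m$ indices. So $q$ specified distinct indices all occur in them with probability at most $(5m/n)^q$. There are at most $\rho^{-4}n^3$ conflicts, and $\rho^{-4}n^3(5m/n)^4\le n^{-0.8}$.

Thus a given block contains a conflict with probability at most $n^{-0.8}$. It contains two conflicts with disjoint index sets with probability at most $n^{-1.6}$. With probability $1-o(1)$, the first event fails for block $T$ and the second fails for all blocks. For $j<T$, the sets $R_j$ and $C_j$ are disjoint, so the four lines of any one conflict then meet all conflicts in block $j$.

*Proof of (P4).* Suppose there are $22$ such colours. For each, take the cell $(a,b)$ of the permutation and a positive cell of that colour in line $v$ of block $j$. Let $w$ be the other index of the latter cell. The two cells form a conflict, so $w,a,b$ are distinct.

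Each index occurs at most once in each position of these triples $(w,a,b)$. Each triple therefore meets at most six others, and four of the triples are pairwise disjoint. For a fixed line $v$ there are at most $\rho^{-4}n^2$ possible triples. A union bound over $v,i,j$ bounds the failure probability by
$$2n^3\big(\rho^{-4}n^2(5m/n)^3\big)^4=o(1).$$

Fix a partition satisfying (P1)–(P4).

**Step 3: matching the blocks.** We process blocks $1,\dots,T-1$ in order. For each colour $s$ we keep a multiplier $w_s$, initially $1$, which becomes $0$ when $s$ is used. On reaching block $j$, every unused colour will satisfy
$$\frac1{w_s}\ge1-(1+\rho/4)\sum_{i<j}A_i(s)\ge\frac\rho4.\tag{12}$$
The last inequality follows from (P2).

Let $B_j$ be obtained from $A_j$ by multiplying the entries of each colour $s$ by the current $w_s$. Stop with failure unless the norm and the absolute values of all line sums of $B_j-A_j$ are at most $\rho^3$. We also make this check on reaching block $T$.

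Suppose $j<T$ and the check succeeds. We construct a random rainbow permutation in block $j$ that contains each cell $e$ with probability at most
$$(1+\rho/4)(B_j)_e.\tag{13}$$

First cover the at most four special lines from (P3), one at a time. In each, choose a cell with probability proportional to its weight in $B_j$. Exclude cells whose colour is already chosen, or whose other line is special or already covered. Since $w_s\le4/\rho$, the excluded weight is $O(\rho^{19})$. So (13) holds for these choices.

Delete the covered rows and columns, and zero the chosen colours. The remaining square matrix has no conflicts. It satisfies the hypotheses of Lemma 9 with $\delta=O(\rho^3)$ and $g=\rho/3$. We can therefore make it doubly stochastic by multiplying its entries by factors $1+O(\rho^2)$. Birkhoff's theorem gives a random permutation with the resulting marginals. It is rainbow because there are no conflicts. This establishes (13).

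Let $r_{j,s}$ be the conditional probability, given the earlier blocks, that this procedure uses colour $s$. After making the choice, update
$$w_s\leftarrow\frac{w_s\,\mathbf 1[s\text{ is not used in block }j]}{1-r_{j,s}}.$$
By (13), $r_{j,s}\le(1+\rho/4)w_sA_j(s)$, where $w_s$ is the value before the update. For a previously unused colour, it follows that
$$\frac{1-r_{j,s}}{w_s}\ge\frac1{w_s}-(1+\rho/4)A_j(s)\ge\frac\rho4.$$
So the update is well defined and preserves (12). We also get $\sum_jr_{j,s}\le4/\rho$. Used colours have multiplier zero and are never used again.

It remains to bound the probability of failure. Fix $j\le T$, and let $A_j^s$ be the part of $A_j$ of colour $s$. For $i<j$, put
$$Y_i=\sum_{s\text{ used in block }i}\frac{w_s}{1-r_{i,s}}A_j^s,$$
using the multipliers before block $i$. Put $Y_i=0$ if the process has stopped. If block $j$ is reached, the update rule gives
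$$B_j-A_j=-\sum_{i<j}(Y_i-\bar Y_i).$$
By (P1) and (P4), each $Y_i$ has line sums $O(\rho^{19})$. Also $\sum_i\bar Y_i\le16\rho^{-2}A_j$ entrywise. Lemma 10 with $t=\rho^3$ bounds the probability of failure at block $j$ by $12m\exp(-\Omega(\rho^{-11}))$. Hence with positive probability no failure occurs. Fix such an outcome.

**Step 4: closing the cycle.** Regard a cell $(u,v)$ as an arc from $u$ to $v$. The chosen cells form $m$ disjoint paths from $V_1$ to $V_T$, and their union is rainbow. Regard each index of $V_0$ as a trivial path. We now have $d=m_T$ paths covering $[n]$. Their last indices form $R_T$ and their first indices form $C_T$, so we can index both the rows and the columns of $B_T$ by these paths.

By Lemma 9(b) and the Schur bound, there is a doubly stochastic matrix $D$ with the same support as $B_T$, such that
$$D_e\le\rho^{-62}/d,\qquad\|D-J/d\|\le1-\rho/3.$$
Let $H$ be the digraph of its positive off-diagonal entries. Put $\gamma=\rho^{62}/2$, $\tau=\gamma/16$ and $\nu=\rho^{126}$. All indegrees and outdegrees of $H$ are at least $\rho^{62}d-1\ge\gamma d$.

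Let $\tau d\le|S|\le(1-\tau)d$, and let $N$ be the set of vertices with at least $\nu d$ inneighbours in $S$. Then $D(S,N^c)\le(\nu d+1)\rho^{-62}\le2\rho^{64}d$. If $|N|<|S|+\nu d$, then
$$D(S,N^c)+D(S^c,N)=2D(S,N^c)+|N|-|S|\le5\rho^{64}d.$$
But Lemma 9(a) bounds the left side below by $\rho\tau d/12=\rho^{63}d/384$, a contradiction. So $H$ is a robust $(\nu,\tau)$-outexpander.

Since $d\ge\rho^{-2000}$, Theorem 11 gives a Hamilton cycle in $H$. Its cells have distinct colours by (P3). These colours were not used earlier, because the cells are positive in $B_T$. Joining the paths along this cycle gives a rainbow cyclic permutation. This proves Proposition 8, and hence Theorem 4. $\square$

## 5. Proofs of Theorems 1–3

For Theorem 1, apply Theorem 4 to $x=J/n$.

For a coloured graph, give the cells $(u,v)$ and $(v,u)$ the colour of the edge $uv$, and colour the other cells arbitrarily. A rainbow cyclic permutation supported on edges is then a rainbow Hamilton cycle. Theorem 2 follows by taking $x=(J-I)/(n-1)$.

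**Proof of Theorem 3.** Let $G$ be the adjacency or biadjacency matrix, and put $r=r(d)=(d+\sqrt{2d-1})/2$. In both cases, $G$ has line sums at least $dn$, and each colour occupies at most $(1-\eta)rn$ cells of its support. We find a doubly stochastic matrix $x$ with
$$\frac{\eta^2}{2n}\,G\le x\le\frac{1+\eta/2}{rn}\,G\tag{14}$$
entrywise. The calculation is a variant of the one for regular spanning subgraphs in [CKO].

Let $R$ be a set of $an$ rows and $C$ a set of $bn$ columns. Put
$$t=a+b-1,\qquad e=G(R,C)/n^2,\qquad e'=G(R^c,C^c)/n^2.$$
By Hoffman's circulation theorem, it suffices to show that
$$\frac{1+\eta/2}{r}\,e-\frac{\eta^2}2e'\ge t.\tag{15}$$
By symmetry assume $a\ge b$. The degree condition gives $e\ge b(d-1+a)=b(d+t-b)$.

If $t\ge0$, then $t\le b\le(1+t)/2$. The function $b(d+t-b)$ is concave in $b$. Its values at the two endpoints are $dt\ge rt$ and $(2d-1+2dt+t^2)/4\ge rt$. Hence $e\ge rt^+$ for every $t$.

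Put $t^-=\max(-t,0)$. Since $a\ge(1+t)/2$, we also have $e\ge b\eta-t^-$. Therefore
$$e'\le1-a=b-t\le(e+2t^-)/\eta.$$
As $r\le1$, the left side of (15) is at least $t^++\eta e/2-\eta(e+2t^-)/2\ge t$. So $x$ exists.

By (14), its entries are at most $8/n$ and its colour weights are at most $1-\eta/2$. Any two rows of $G$ have at least $2\eta n$ common nonzero positions. So every entry of the doubly stochastic matrix $xx^\top$ is at least $\eta^5/(2n)$, and
$$\|x-J/n\|^2=\|xx^\top-J/n\|\le1-\eta^5/2.$$
Since $\varepsilon=\eta^6$, Theorem 4 applies and proves both assertions.

For optimality, we extend the constructions of [CP2, PY]. Fix $d\in(1/2,1)$ and put $t=\sqrt{2d-1}$. Join an independent set $I$ of size $\lfloor(1-t)n/2\rfloor$ completely to the set $W$ of remaining vertices. On $W$, place an almost regular graph of minimum degree $\lceil dn\rceil-|I|$. It has $(t(1+t)^2/8+o(1))n^2$ edges, and the whole graph has minimum degree at least $dn$.

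Colour the edges inside $W$ as evenly as possible with $\lceil tn\rceil-1$ colours, and give all other edges distinct new colours. This colouring is $(r(d)/2+o(1))n$-bounded. Every Hamilton cycle has $n-2|I|\ge tn$ edges inside $W$, so none is rainbow.

The coloured adjacency matrix of this graph defines a bipartite graph with an $(r(d)+o(1))n$-bounded colouring. By the same count, it has no rainbow perfect matching. $\square$
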